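\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bM}{\mathbf{M}}

\title{On the approximation of the entangled value of unique games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper deals with a question of Kempe, Regev and Toner: how well can the entangled value $\omega^*$ of a unique game be approximated? Their method gives a number $\sigma$ such that $\sigma^2/4 \leq \omega^* \leq \sigma$. We prove that no algorithm, whatever its running time, improves on the exponent $2$. In particular, there is no constant-factor approximation. We begin by attaching to each Turing machine a unique game whose questions describe affine maps. A Fourier analysis of the provers' measurements then shows that, for $c = 1/2, 1/4, \dots$ and $c^2 < s < c$, it is undecidable whether $\omega^* \geq c$ or $\omega^* \leq s$. The bound is stable under parallel repetition, so that for the amortized value $s = c^2$ is the exact frontier between polynomial time and undecidability. The last section draws consequences for $d$-to-$d$ games and shows that the largest gap between the commuting-operator and the entangled values of a unique game is quadratic.
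\end{abstract}

\maketitle

\section{Reminder and motivation}
A two-prover game involves a referee and two provers, Alice and Bob, who cannot communicate. The referee draws a triple $(q,q',R)$ from a finitely supported law with rational weights, sends $q$ to Alice and $q'$ to Bob, and accepts their answers $a,a'$ when $(a,a') \in R$. The game is called
\begin{itemize}
\item \emph{unique} if $R$ is always the graph of a permutation,
\item \emph{linear} if the answers lie in a finite abelian group and $R$ prescribes $a-a'$,
\item \emph{$d$-to-$d$} if $R$ matches each answer of either prover with at most $d$ answers of the other.
\end{itemize}
When $R$ is a function of $(q,q')$, we say that the game has no private coins. Khot conjectured that it is NP-hard to tell unique games of classical value close to $1$ from those of classical value close to $0$ (\cite{Khot}). The analogous statement for $2$-to-$2$ games was established in \cite{KMS1}, \cite{DKKMS1}, \cite{DKKMS2}, \cite{BKS}, \cite{KMS2}, and a proof of the conjecture itself is announced in \cite{OAI}. The picture changes when the provers share a finite-dimensional entangled state. Let $\omega^*(G)$ be the supremum of their winning probabilities. Let $G^N$ be the game in which $N$ independent copies of $G$ are played at once and must all be won, and define the amortized value by
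\begin{equation*}
\omega_{\infty}(G) := \sup_{N \geq 1} \omega^*(G^N)^{1/N}.
\end{equation*}
For general games, no algorithm approximates $\omega^*$ (\cite{JNVWY}), whereas for unique games with two answers $\omega^*$ is the value of a semidefinite program (\cite{Tsi}). Kempe, Regev and Toner discovered that such a program remains useful for any number of answers (\cite{KRT}). From a unique game of entangled value $1-\epsilon$, they compute in polynomial time a strategy of value at least $1-6\epsilon$, and at least $1-4\epsilon$ if the game is linear. Their rounding is also meaningful for small values. As we recall in the last section, it shows that the value $\sigma(G)$ of a semidefinite program satisfies
\begin{equation}\label{Sandwich}
\frac{1}{4}\sigma(G)^2 \leq \omega^*(G) \leq \sigma(G), \qquad \sigma(G)^2 \leq \omega_{\infty}(G) \leq \sigma(G)
\end{equation}
for every unique game. In the introduction of \cite{KRT}, they ask whether better algorithms exist, based for instance on a better rounding or on a tighter semidefinite program.

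The lower bounds obtained since then concern small gaps. Culf and Mastel proved that the gapped $3$-colouring game is undecidable (\cite{CM}). By drawing at random one of the two allowed differences of colours, one gets a small undecidable gap for linear games with three answers. Cleve, Culf and Taller obtained an undecidable gap of about $10^{-8}$ near the value $3/4$ for the related class of tilted XOR games (\cite{CCT}). On the algorithmic side, a ratio $0.864$ is achieved in \cite{CMS} for noncommutative Max-$3$-Cut. The quantum unique games conjecture of \cite{MS} concerns a different quantity, in which commutation relations are imposed on the measurements. To our knowledge, a constant-factor approximation of $\omega^*$ for all unique games had not been ruled out.

We shall prove that the square in \eqref{Sandwich} is unavoidable. Let $\varphi$ be the piecewise linear function on $(0,1]$ which interpolates $c \mapsto c^2$ at the points $1,1/2,1/4,\dots$, so that
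\begin{equation*}
c^2 \leq \varphi(c) \leq \frac{9}{8}c^2, \qquad \varphi(c/2) = \varphi(c)/4.
\end{equation*}
Let $d \in \{1,2,4,\dots\}$, $0<c<1$ and $s > \varphi(c)/d$. Our main result, Theorem \ref{Main} below, computes from any Turing machine a $d$-to-$d$ game $G$, linear if $d=1$, such that
\begin{equation}\label{Gap}
\omega^*(G) \geq c \ \textrm{ if the machine halts}, \qquad \omega^*(G) \leq \omega_{\infty}(G) \leq s \ \textrm{ otherwise}.
\end{equation}
Hence no computable quantity satisfies \eqref{Sandwich} with an exponent smaller than $2$. Moreover, when $c$ is a power of $1/2$, deciding between $\omega_{\infty} \geq c$ and $\omega_{\infty} \leq s$ takes polynomial time for $s < c^2/d$ and is impossible for $c^2/d < s < c$. For $\omega^*$ itself we locate the frontier only up to a constant factor, which is smaller than $2$ for linear games at these values of $c$.

Our starting point is the theorem of Taller and Vidick on linear system games (\cite{TV}). The architecture of the reduction is borrowed from the classical proof of the $2$-to-$2$ theorem. It uses a sparse repetition with a covering property (\cite{KS}, \cite{KMS1}), an identification of questions coming from different lists of equations (\cite{KMS1}, \cite{DKKMS1}), and the low-rank noise of the short code (\cite{BKS}). The classical soundness analysis, however, cannot hold for entangled provers, since its conclusion would contradict \eqref{Sandwich}. We show that exactly its first level survives. The noise multiplies characters of rank one by about $c$, and characters of higher rank by at most $\varphi(c)$. It therefore suffices to prove that the observables of any strategy have almost no weight in rank one. We do this by a fourth moment computation, whose scalar ancestor is in \cite{DKKMS2}, followed by a decoding in which squares of Fourier coefficients serve as measurements, as in \cite{TV} after \cite{Has}. Both steps are arranged so as to hold for an arbitrary shared state and to be multiplicative over the copies of the game.

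\section{A sparse repetition of linear system games}
We first fix a convenient form for strategies. Use the Schmidt decomposition of the shared state and transpose Bob's matrices. A strategy then consists of a positive definite matrix $D$ with $\Tr(D^2) = 1$, and of measurements $(A^q_a)_a$, $(B^{q'}_{a'})_{a'}$, that is, families of positive semidefinite matrices summing to ${\bf 1}$. The answers $(a,a')$ have probability $\langle A^q_a, B^{q'}_{a'} \rangle$, where
\begin{equation*}
\langle A,B \rangle := \Tr(DADB).
\end{equation*}
This is a scalar product on Hermitian matrices, nonnegative on pairs of positive semidefinite ones, and $\|\cdot\|$ stands for its norm. Hermitian contractions have norm at most $1$. For any measurement $(A_a)$, any $A \geq 0$ and any Hermitian $h, h_1,\dots,h_4$, one has
\begin{gather}
\sum_a \|A_a\|^2 \leq 1, \qquad \langle A,h \rangle^2 \leq \langle A,{\bf 1} \rangle \langle A,h^2 \rangle, \label{CS1} \\
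|\Tr(Dh_1h_2Dh_3h_4)| \leq \langle h_1^2,h_4^2 \rangle^{1/2} \langle h_2^2,h_3^2 \rangle^{1/2} \leq \frac{1}{4}\sum_{r=1}^4 \|h_r^2\|^2. \label{CS2}
\end{gather}
The first inequality comes from $\sum_{a,a'} \langle A_a,A_{a'} \rangle = 1$. The second is the Cauchy--Schwarz inequality for the positive functional $\Tr(DAD\,\cdot)$. For \eqref{CS2}, apply the Cauchy--Schwarz inequality to the trace of the product of $h_4Dh_1$ and $h_2Dh_3$. Note also that positive semidefinite matrices whose sum is at most ${\bf 1}$ can be enlarged to a measurement, and that this can only increase a winning probability.

An \emph{equation} $e$ is a relation $x_1+x_2+x_3 = b_e$ between three variables over $\F$. We denote by $X_e \subset \F^3$ its affine plane of solutions, and we set $X_x = \F$ for a variable $x$. A rational law on a finite set of equations defines a \emph{linear system game} $\cL$. Alice receives a random equation $e$ and answers a point of $X_e$. Bob receives one of its three variables, chosen uniformly, and answers a bit. They win if they give the same value to this variable. We need two results from the literature.

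\begin{teo}[\cite{TV}]\label{TV}
There is $\omega_0 < 1$ with the following property. For every $\epsilon > 0$, there is a computable map from Turing machines to linear system games such that $\omega^*(\cL) \geq 1-\epsilon$ if the machine halts, and $\omega^*(\cL) \leq \omega_0$ otherwise.
\end{teo}

\begin{teo}[\cite{DSV}]\label{DSV}
There are absolute constants $C_1,C_2 > 0$ such that, for any game $G$ without private coins in which each answer of Alice is matched with at most one answer of Bob,
\begin{equation*}
\omega^*(G^N) \leq \left[1 - C_1(1-\omega^*(G))^{C_2}\right]^{N/2}, \quad N \geq 1.
\end{equation*}
\end{teo}

In particular, there is an absolute constant $\rho < 1$ such that $\omega^*(\cL) \leq \omega_0$ implies $\omega^*(\cL^N) \leq \rho^N$ for all $N$.

Now fix an integer $n$ and a number $\beta \in (0,1)$. For a list $V = (f_1,\dots,f_n)$ whose entries are equations or variables, put $X_V := X_{f_1} \times \dots \times X_{f_n}$. Throughout the paper, $U$ is a list of $n$ independent equations drawn from the law of $\cL$. The list $V$ is obtained from $U$ by replacing each equation, independently and with probability $\beta$, by one of its variables chosen uniformly. We write $\pi: X_U \rightarrow X_V$ for the restriction map. In the game $H$, Alice receives $U$ and answers $z \in X_U$, Bob receives $V$ and answers $w \in X_V$, and they win if $\pi(z) = w$.

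\begin{pro}\label{Outer}
If $\omega^*(\cL) \leq \omega_0$, then $\omega^*(H^N) \leq \tau^N$ for all $N$, where
\begin{equation*}
\tau := e^{-(1-\rho)\beta n}.
\end{equation*}
\end{pro}

{\it Proof}: Condition on the set of positions where a replacement occurs, and on the equations at the other positions. If there are $t$ replacements, the remaining questions are those of $\cL^t$, and the provers have to win this game. Since $t$ is binomial with parameters $(nN,\beta)$, they succeed with probability at most $\E \rho^t = (1-(1-\rho)\beta)^{nN} \leq \tau^N$. $\hfill \blacksquare$

\section{A game played on affine maps}
Let $K := \F^{\ell}$, endowed with its usual dot product, and put $k := 2^{\ell}$. For any list $V = (f_1,\dots,f_n)$, let $\cM_V$ be the group of affine maps from $X_V$ to $K$. The three nonzero linear forms on the direction of a plane $X_e$ are its three coordinates. Therefore every $M \in \cM_V$ can be written in a unique way as
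\begin{equation*}
M(z_1,\dots,z_n) = \kappa(M) + \sum_{p=1}^n M^{(p)}(z_p), \qquad \kappa(M) \in K,
\end{equation*}
where each affine map $M^{(p)} : X_{f_p} \rightarrow K$ is, according to its rank, of one of the following types. We attach a record to each of them.
\begin{itemize}
\item $M^{(p)} = 0$. The record is blank.
\item $M^{(p)}$ is the value of a variable $x$ occurring in $f_p$, times a vector $v \neq 0$. The record is $(x,v)$.
\item $f_p$ is an equation $e$, and $M^{(p)}$ is injective and vanishes at $(b_e,0,0)$. The record is $(e,M^{(p)})$.
\end{itemize}
Let $q(M)$ be the sequence of the $n$ records, and call $[M] := (q(M),\kappa(M))$ the \emph{description} of $M$. A record of one of the first two types does not mention any equation, whence
\begin{equation}\label{Fold}
[M \circ \pi] = [M], \qquad M \in \cM_V.
\end{equation}
Given $U$, let $\mu_U$ be the uniform law on $\cM_U$. Let $\overline{\mu}_U$ be the law of $M \circ \pi$ when $V$ is drawn from $U$ and $M$ is uniform in $\cM_V$. The covering property of \cite{KS}, \cite{KMS1} takes here the following form.

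\begin{pro}\label{Cover}
For every $U$, the total mass of $|\mu_U - \overline{\mu}_U|$ is at most
\begin{equation*}
\gamma := \big(e^{k\beta^2 n} - 1\big)^{1/2}.
\end{equation*}
\end{pro}

{\it Proof}: Under both laws, $\kappa(M), M^{(1)},\dots,M^{(n)}$ are independent and $\kappa(M)$ is uniform. Under $\mu_U$, each $M^{(p)}$ is uniform on a set of $k^2$ maps. If the $p$-th equation is replaced by a variable, each value of $M^{(p)}$ has probability at most $1/k$, so that its law has a density $f \leq k$ with respect to the uniform one. Hence $d\overline{\mu}_U/d\mu_U$ is a product of $n$ independent factors $1+\beta(f-1)$, and its variance is at most $(1+k\beta^2)^n - 1 \leq \gamma^2$. The Cauchy--Schwarz inequality ends the proof. $\hfill \blacksquare$ \\

We can now define the game. Fix $d = 2^j$ and a rational law on the integers $m \in [j,\ell]$, and put
\begin{equation*}
\lambda_1 := \E\, 2^{-m}, \qquad \lambda_2 := \E\, 4^{-m}.
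\end{equation*}
The referee of $G_d$ draws $U$ and $m$ independently. Then come three independent uniform choices: a map $M \in \cM_U$, a linearly independent family $v_1,\dots,v_m$ in $K$, and a family of affine forms $b_1,\dots,b_m : X_U \rightarrow \F$. Set
\begin{equation*}
M' := M + \sum_{r=1}^m b_r v_r.
\end{equation*}
Alice receives $q(M)$, Bob receives $q(M')$, and they answer $a,a' \in K$. Writing
\begin{equation*}
y := a + \kappa(M), \qquad y' := a' + \kappa(M'),
\end{equation*}
the referee accepts if $y+y'$ lies in the span of $v_1,\dots,v_j$. This is a $d$-to-$d$ game with $k$ answers. For $d=1$ the condition reads $y=y'$, and the game is linear. Its private coins will be removed at the end of the next section.

\begin{lem}\label{Shift}
Fix a strategy for $N$ copies and condition on the integers $m$ of these copies. The probability that $y+y' = \sum_r \varepsilon_r v_r$ in every copy does not depend on the bits $\varepsilon_r$ prescribed in the various copies. In particular, $\omega^*(G_d^N) = d^N \omega^*(G_1^N)$.
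\end{lem}

{\it Proof}: The substitution $b_r \mapsto b_r + \varepsilon_r$ preserves the law of the referee's choices and both questions, and it adds $\sum_r \varepsilon_r v_r$ to $\kappa(M')$. For the last assertion, winning $G_d^N$ is the disjoint union of $d^N$ of these events, and one of them is winning $G_1^N$. $\hfill \blacksquare$

\begin{pro}\label{Complete}
One has $\omega^*(G_d) \geq d\lambda_1\left[1 - 6n(1-\omega^*(\cL))\right]$.
\end{pro}

{\it Proof}: Let $(D,A,B)$ be a strategy which loses $\cL$ with probability $\epsilon$. For a variable $x$ of $e$, let $A^{e,x}$ be the binary measurement which reads the value of $x$ in the outcome of $A^e$, and set
\begin{equation*}
\epsilon_{e,x} := 1 - \sum_{w \in \F} \langle A^{e,x}_w, B^x_w \rangle.
\end{equation*}
By the Cauchy--Schwarz inequality and \eqref{CS1}, both $\sum_w \|A_w^{e,x}\|^2$ and $\sum_w \|B_w^x\|^2$ are at least $(1-\epsilon_{e,x})^2$. So if each prover uses either of the measurements $A^{e,x}, B^x$, their outcomes differ with probability at most $2\epsilon_{e,x}$.

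In $G_d$, the provers use $D^{\otimes n}$ and follow the same rule. On the $p$-th factor, a prover does nothing if the $p$-th record is blank, applies $B^x$ if it names a variable $x$, and applies $A^e$ if it names an equation $e$. The outcome suffices to evaluate the map written in the record, and the answer is the sum of these $n$ values.

Say that there is a conflict at position $p$ if the two outcomes give different values to some variable. Given the referee's choices, this has probability at most $2\sum_x \epsilon_{e,x}$, where $e$ is the $p$-th equation of $U$. The mean of this bound over $e$ is $6\epsilon$. In the absence of conflict, both outcomes are restrictions of a common point of $X_e$: either one of them is such a point, or at most two variables have received a value. Hence, conditionally on $m$ and with probability at least $1-6n\epsilon$, there is $z \in X_U$ such that $y = M(z)$ and $y' = M'(z)$. In that case $y+y'$ lies in the span of $v_1,\dots,v_m$. By Lemma \ref{Shift}, the conditional winning probability is at least $d2^{-m}(1-6n\epsilon)$. $\hfill \blacksquare$

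\begin{rem}
Theorem \ref{TV} is proved in \cite{TV} for synchronous strategies, and its extension to arbitrary ones is outlined in Section 6 there. This extension also follows from the first paragraph above. If both provers use $A^e$ on equations and $B^x$ on variables, they answer the same question differently with probability at most $6\epsilon$. By \cite{Vid}, their correlation is then close, on average over the questions, to a mixture of synchronous ones, with an error which depends only on $\epsilon$ and vanishes with it.
\end{rem}

\section{Fourier derivation of the upper bound}
The main step towards \eqref{Gap} is the following estimate.

\begin{pro}\label{Sound}
If $\omega^*(\cL) \leq \omega_0$, then
\begin{equation*}
\omega_{\infty}(G_d) \leq d\left(\lambda_2 + \frac{1}{k} + \eta\right), \qquad \eta := \left(\frac{7}{k} + (\gamma + \sqrt{\tau})^2\right)^{1/4}.
\end{equation*}
\end{pro}

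The assumption on $\cL$ is used only in the next lemma. From now on the index $i$ labels copies of the game: the lists $U_i$ are independent and, unless otherwise stated, the maps $M_i$ are independent and uniform in $\cM_{U_i}$.

\begin{lem}\label{Decode}
Assume $\omega^*(\cL) \leq \omega_0$. Let $J$ be a finite set, let $\alpha_i \in K \setminus \{0\}$ for $i \in J$, and let $\Psi$ be a function of the descriptions $([M_i])_{i \in J}$ whose values are Hermitian contractions. For $\bU = (U_i)_{i \in J}$ and $z \in \prod_{i \in J} X_{U_i}$, put
\begin{equation*}
\widehat{\Psi}(\bU,z) := \E_{(M_i)}\Big[\Psi \prod_{i \in J} (-1)^{\alpha_i \cdot M_i(z_i)}\Big].
\end{equation*}
Then, for every choice of $D$,
\begin{equation*}
\E_{\bU} \sum_z \|\widehat{\Psi}(\bU,z)^2\|^2 \leq (\gamma + \sqrt{\tau})^{2|J|}.
\end{equation*}
\end{lem}

{\it Proof}: Since no $\alpha_i$ vanishes, distinct points $z$ give distinct characters of $\prod_i \cM_{U_i}$. All the Fourier coefficients of $\Psi$ are Hermitian, and their squares sum to $\E \Psi^2$. Thus
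\begin{equation}\label{Bessel}
\sum_z \widehat{\Psi}(\bU,z)^2 \leq {\bf 1}.
\end{equation}
For a family $h = (h(\bU,z))$ of Hermitian matrices, set
\begin{equation*}
\mathcal{N}(h)^2 := \E_{\bU} \sum_z \langle \widehat{\Psi}(\bU,z)^2, h(\bU,z)^2 \rangle.
\end{equation*}
This is a nonnegative quadratic form in $h$, so that $\mathcal{N}$ is a seminorm. We have to prove that $\mathcal{N}(\widehat{\Psi}) \leq (\gamma + \sqrt{\tau})^{|J|}$.

By Proposition \ref{Cover}, we may write $\mu_U = \overline{\mu}_U + \gamma\, \theta_U \nu_U$, where $\nu_U$ is a probability measure on $\cM_U$ and $\theta_U$ is a real function bounded by $1$ in absolute value. Expanding the product of the measures $\mu_{U_i}$ gives
\begin{equation}\label{Expand}
\widehat{\Psi} = \sum_{L \subset J} \gamma^{|J \setminus L|} h_L,
\end{equation}
where $h_L$ is defined like $\widehat{\Psi}$, with $\overline{\mu}_{U_i}$ for $i \in L$ and $\theta_{U_i}\nu_{U_i}$ for $i \notin L$.

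Fix $L$ and let $\zeta := (U_i,M_i)_{i \notin L}$, where $M_i$ has law $\nu_{U_i}$. For $\mathbf{V} = (V_i)_{i \in L}$ and $w \in \prod_{i \in L} X_{V_i}$, define
\begin{equation*}
B_{\zeta}(\mathbf{V},w) := \E\Big[\Psi \prod_{i \in L} (-1)^{\alpha_i \cdot M_i(w_i)}\Big],
\end{equation*}
where $M_i$ is uniform in $\cM_{V_i}$ for $i \in L$, and the other arguments of $\Psi$ are given by $\zeta$. As for \eqref{Bessel}, one has $\sum_w B_{\zeta}(\mathbf{V},w)^2 \leq {\bf 1}$. Write $\pi z_L := (\pi_i(z_i))_{i \in L}$. Then \eqref{Fold} yields
\begin{equation*}
h_L(\bU,z) = \E\Big[ B_{\zeta}(\mathbf{V},\pi z_L) \prod_{i \notin L} \theta_{U_i}(M_i)(-1)^{\alpha_i \cdot M_i(z_i)} \,\Big|\, \bU \Big].
\end{equation*}
Since $(\E X)^2 \leq \E X^2$ for a random Hermitian matrix $X$, it follows that
\begin{equation*}
\mathcal{N}(h_L)^2 \leq \E \sum_z \langle \widehat{\Psi}(\bU,z)^2, B_{\zeta}(\mathbf{V},\pi z_L)^2 \rangle.
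\end{equation*}
Now freeze $\zeta$, which is independent of $(U_i,V_i)_{i \in L}$, and play $H^{|L|}$ as follows. On the question $(U_i)_{i \in L}$, Alice obtains $z$ from the family $(\widehat{\Psi}(\bU,z)^2)_z$ and answers $(z_i)_{i \in L}$. On the question $\mathbf{V}$, Bob uses the family $(B_{\zeta}(\mathbf{V},w)^2)_w$. Both families have sum at most ${\bf 1}$, so Proposition \ref{Outer} gives $\mathcal{N}(h_L)^2 \leq \tau^{|L|}$. The lemma follows from \eqref{Expand} and the triangle inequality. $\hfill \blacksquare$ \\

{\it Proof of Proposition \ref{Sound}}: By Lemma \ref{Shift} we may take $d=1$. We start by diagonalizing the noise. Given $U$, let $T$ be the operator on functions on $\cM_U$ defined by $TF(M) = \E[F(M') \,|\, M]$. The group $\cM_U$ is the tensor product of $K$ with the space of affine forms on $X_U$. Its characters $\chi_S$ are therefore indexed by the linear maps $S$ from that space to $K$, through $\chi_S(bv) = (-1)^{S(b) \cdot v}$. Averaging first over $b_1,\dots,b_m$, we get $T\chi_S = t(S)\chi_S$, where $t(S)$ is the probability that $v_1,\dots,v_m$ are all orthogonal to the image of $S$. Conditioning uniform vectors to be linearly independent only lowers this probability, so
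\begin{equation*}
0 \leq t(S) \leq \E\, 2^{-m \operatorname{rank}(S)}.
\end{equation*}
For $\alpha \in K$, let $\Pi_{\alpha}$ be the conditional expectation given the affine form $\alpha \cdot M$. It fixes $\chi_S$ if $\operatorname{Im} S \subset \{0,\alpha\}$, and annihilates it otherwise. Say that $F$ has \emph{type} $\alpha$ if $F(M+u) = (-1)^{\alpha \cdot u}F(M)$ for every constant $u \in K$. The expansion of such a function involves only maps $S$ with $S(1) = \alpha$, and for these
\begin{equation}\label{Eigen}
t(S) \leq \lambda_2 + {\bf 1}_{\{\alpha = 0\}} + {\bf 1}_{\{\operatorname{Im} S \subset \{0,\alpha\}\}}.
\end{equation}
Finally, a linear functional on affine forms which sends the constant $1$ to $1$ is the evaluation at a point. Hence, if $F$ has type $\alpha \neq 0$, then $\Pi_{\alpha}F$ is the part of its expansion carried by the characters
\begin{equation}\label{RankOne}
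M \mapsto (-1)^{\alpha \cdot M(z)}, \qquad z \in X_U.
\end{equation}

Consider now a strategy for $G_1^N$. For $\bM = (M_1,\dots,M_N)$ and $y \in K^N$, let $A_y(\bM)$ be Alice's matrix for the questions $q(M_i)$ and the answers $y_i + \kappa(M_i)$. For $\alpha \in K^N$, put
\begin{equation*}
F_{\alpha}(\bM) := \sum_{y \in K^N} (-1)^{\alpha \cdot y} A_y(\bM).
\end{equation*}
This is a Hermitian contraction which depends only on the descriptions $[M_i]$, and it has type $\alpha_i$ in the variable $M_i$. Define $F'_{\alpha}$ in the same way for Bob. With $\alpha$ uniform in $K^N$, the winning probability equals
\begin{equation*}
\E_{\alpha,\bU,\bM} \langle F_{\alpha}, T^{\otimes N} F'_{\alpha} \rangle.
\end{equation*}
Since $T$ is positive semidefinite, the Cauchy--Schwarz inequality reduces the proof to the case $F' = F$. For $I \subset \{1,\dots,N\}$, let $\Pi^I_{\alpha}$ act as $\Pi_{\alpha_i}$ on each variable $M_i$ with $i \in I$. Multiplying the inequalities \eqref{Eigen} and using Parseval's identity, we obtain
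\begin{equation*}
\E \langle F_{\alpha}, T^{\otimes N} F_{\alpha} \rangle \leq \sum_{I} \E\Big[\|\Pi^I_{\alpha}F_{\alpha}\|^2 \prod_{i \notin I} \left(\lambda_2 + {\bf 1}_{\{\alpha_i = 0\}}\right)\Big].
\end{equation*}
The right-hand side will be at most $(\lambda_2 + 1/k + \eta)^N$ once we know that, for every $I$ and all fixed values of $(\alpha_i,U_i,M_i)_{i \notin I}$,
\begin{equation}\label{Weight}
W := \E \|\Pi^I_{\alpha}F_{\alpha}\|^2 \leq \eta^{|I|}.
\end{equation}

So fix these values and regard $\alpha$ as a uniform element of $K^I$. Set
\begin{equation*}
g_{\alpha} := \Pi^I_{\alpha}F_{\alpha}, \qquad h_y := \E_{\alpha} (-1)^{\alpha \cdot y} g_{\alpha}, \quad y \in K^I.
\end{equation*}
These are Hermitian matrices depending on $(\bU,\bM)$. As $\Pi^I_{\alpha}$ is an orthogonal projection,
\begin{equation*}
W = \E \langle F_{\alpha}, g_{\alpha} \rangle = \E_{\bU,\bM} \sum_{y,\tilde{y}} \pm \langle A_{(y,\tilde{y})}, h_y \rangle,
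\end{equation*}
where $\tilde{y}$ collects the coordinates outside $I$ and the sign depends on $\tilde{y}$. We use the second inequality of \eqref{CS1}, and then the first one for the measurement $(\sum_{\tilde{y}} A_{(y,\tilde{y})})_y$, each followed by the Cauchy--Schwarz inequality. This gives
\begin{equation*}
W^2 \leq \E \sum_{y,\tilde{y}} \langle A_{(y,\tilde{y})}, h_y^2 \rangle \leq \Big(\E \sum_y \|h_y^2\|^2\Big)^{1/2}.
\end{equation*}
Expanding the four factors $h_y$ and summing over $y$, we arrive at
\begin{equation}\label{Fourth}
W^4 \leq \E_{\alpha^1,\alpha^2,\alpha^3}\, \E_{\bU,\bM} \Tr\left(D g_{\alpha^1} g_{\alpha^2} D g_{\alpha^3} g_{\alpha^4}\right),
\end{equation}
where $\alpha^1,\alpha^2,\alpha^3$ are independent and uniform in $K^I$, and $\alpha^4 := \alpha^1+\alpha^2+\alpha^3$.

Fix these four elements, and let $J$ be the set of $i \in I$ for which $\alpha^1_i,\alpha^2_i,\alpha^3_i$ are linearly independent. Note that $\alpha^r_i \neq 0$ for $i \in J$ and $1 \leq r \leq 4$. Freeze $(U_i,M_i)$ for $i \in I \setminus J$ as well. Then
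\begin{equation*}
\Psi_r := \Pi^{I \setminus J}_{\alpha^r} F_{\alpha^r}
\end{equation*}
is an average of $F_{\alpha^r}$ over variables with indices outside $J$, for a law which does not involve the copies in $J$. It is therefore a function of $([M_i])_{i \in J}$ alone, its values are Hermitian contractions, and it has type $\alpha^r_i$ in $M_i$. According to \eqref{RankOne}, and with the notation of Lemma \ref{Decode},
\begin{equation*}
g_{\alpha^r} = \sum_z \widehat{\Psi}_r(\bU,z) \prod_{i \in J} (-1)^{\alpha^r_i \cdot M_i(z_i)}.
\end{equation*}
For $i \in J$, the affine forms $\alpha^r_i \cdot M_i$, $1 \leq r \leq 3$, are independent and uniform, and their sum is $\alpha^4_i \cdot M_i$. Consequently, for $z^1,\dots,z^4 \in X_{U_i}$,
\begin{equation*}
\E_{M_i} \prod_{r=1}^4 (-1)^{\alpha^r_i \cdot M_i(z^r)} = {\bf 1}_{\{z^1 = z^2 = z^3 = z^4\}}.
\end{equation*}
The mean of the trace in \eqref{Fourth} over $(U_i,M_i)_{i \in J}$ is thus
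\begin{equation*}
\E_{\bU} \sum_z \Tr\big(D \widehat{\Psi}_1 \widehat{\Psi}_2 D \widehat{\Psi}_3 \widehat{\Psi}_4\big)(\bU,z).
\end{equation*}
By \eqref{CS2} and Lemma \ref{Decode}, its modulus is at most $(\gamma+\sqrt{\tau})^{2|J|}$. Lastly, the events $\{i \notin J\}$, $i \in I$, are independent. Each has probability at most $7/k$, because three vectors have seven nontrivial linear combinations. Hence
\begin{equation*}
W^4 \leq \left(\frac{7}{k} + (\gamma+\sqrt{\tau})^2\right)^{|I|},
\end{equation*}
which is \eqref{Weight}. $\hfill \blacksquare$ \\

The games considered in \cite{KRT} have no private coins. We meet this requirement by using the inner product as a two-source extractor (\cite{CG}).

\begin{pro}\label{Coins}
For every rational $\delta > 0$, one can compute from $G_d$ a game $G$ without private coins, which uses the same answers and the same relations, and satisfies
\begin{equation*}
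\omega^*(G) \geq \omega^*(G_d) - \delta, \qquad \omega_{\infty}(G) \leq \omega_{\infty}(G_d) + \delta.
\end{equation*}
\end{pro}

{\it Proof}: The referee of $G_d$ checks that $a+a' \in Z$, for a random set $Z \subset K$ with $d$ elements. The indicator of this event is $\E_{\alpha} f_{\alpha}(Z)(-1)^{\alpha \cdot (a+a')}$, where $f_{\alpha}(Z) := \sum_{u \in Z}(-1)^{\alpha \cdot u}$. The two questions have the same law, and on its real $L^2$ space we define $C_{\alpha}$ by
\begin{equation*}
(g,C_{\alpha}g') := \E\, f_{\alpha}(Z) g(q) g'(q').
\end{equation*}
The substitution used in Lemma \ref{Shift} shows that $(g,C_{\alpha}g) = d\,\E[\tilde{g}\, T\tilde{g}]$, where $\tilde{g}(M) = (-1)^{\alpha \cdot \kappa(M)} g(q(M))$, and likewise for the bilinear form. So $C_{\alpha}$ is symmetric and positive semidefinite.

Choose an integer $Q$ and sets $Z(q,q',t)$, $t \in \mathbb{Z}/Q\mathbb{Z}$, such that a uniform $t$ reproduces the conditional law of $Z$ given $(q,q')$. In the game $G$, the questions are $(q,\xi)$ and $(q',\xi')$, where the tags $\xi,\xi' \in (\mathbb{Z}/Q\mathbb{Z})^r$ are uniform and independent of each other and of $(q,q')$. The referee uses the set $Z(q,q',\xi \cdot \xi')$. Let $\widetilde{C}_{\alpha}$ be the corresponding operator, and expand $f_{\alpha}(Z(q,q',t))$ along the characters $\chi$ of $\mathbb{Z}/Q\mathbb{Z}$. The trivial character contributes $C_{\alpha} \otimes P$, where $P$ is the average over the tag. Any other character has a coefficient bounded by $d$, and by Parseval's identity the kernel $\chi(\xi \cdot \xi')$ has operator norm at most $2^{-r/2}$ for the uniform law. So we can compute an $r$ for which $\widetilde{C}_{\alpha} - C_{\alpha} \otimes P$ has operator norm at most $dQ2^{-r/2} \leq \delta$. The first inequality follows by letting the provers ignore the tags.

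Next, put $S_{\alpha} := C_{\alpha} \otimes P + \delta\, \mathrm{Id}$. Then $|(g,\widetilde{C}_{\alpha}g')|^2 \leq (g,S_{\alpha}g)(g',S_{\alpha}g')$. This means that $S_{\alpha}^{-1/2}\widetilde{C}_{\alpha}S_{\alpha}^{-1/2}$ is a contraction, a property which passes to tensor products. For a strategy in $G^N$ and $\alpha \in K^N$, let $O_{\alpha} := \sum_a (-1)^{\alpha \cdot a}A_a$, seen as a function of Alice's questions with values in the Euclidean space of Hermitian matrices. The winning probability is at most the geometric mean of
\begin{equation*}
\E_{\alpha} \big(O_{\alpha}, (S_{\alpha_1} \otimes \dots \otimes S_{\alpha_N}) O_{\alpha}\big) = \sum_{I \subset \{1,\dots,N\}} \delta^{N-|I|} p_I
\end{equation*}
and of the same quantity for Bob. Here $p_I$ is the probability of success in the following experiment. Both provers use Alice's measurements. In the copies in $I$, they receive independent tags and must win $G_d$. In the other copies, they receive identical questions and must give identical answers. Freezing the tags and the latter questions gives $p_I \leq \omega_{\infty}(G_d)^{|I|}$, and the second inequality follows. $\hfill \blacksquare$ \\

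It only remains to choose the parameters.

\begin{teo}\label{Main}
Let $d \in \{1,2,4,\dots\}$, $0<c<1$ and $s > \varphi(c)/d$. There are an integer $k$ and a computable map from Turing machines to $d$-to-$d$ games $G$ with $k$ answers and no private coins, linear if $d=1$, such that
\begin{itemize}
\item $\omega^*(G) \geq c$ if the machine halts,
\item $\omega^*(G^N) \leq s^N$ for every $N \geq 1$ if it does not.
\end{itemize}
\end{teo}

{\it Proof}: Since $\varphi$ is continuous, there are rationals $c' \in (c,1)$ and $\delta > 0$ with $c' - 2\delta \geq c$ and $\varphi(c')/d + 2\delta \leq s$. Write $d = 2^j$. Choose a law for $m$, carried by two consecutive integers not smaller than $j$, such that $\lambda_1 = c'/d$. Then $\lambda_2 = \varphi(c'/d) = \varphi(c')/d^2$. Take $\ell$ larger than both integers, and so large that $d(1/k + (8/k)^{1/4}) \leq \delta$. Next let $n = t^3$ and $\beta = t^{-2}$ for an integer $t \geq 2$, so that
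\begin{equation*}
\tau = e^{-(1-\rho)t}, \qquad \gamma = (e^{k/t}-1)^{1/2},
\end{equation*}
and fix $t$ such that $(\gamma+\sqrt{\tau})^2 \leq 1/k$. Finally set $\epsilon = \delta/(6n)$. None of these choices depends on the machine.

Given a machine, compute $\cL$ by Theorem \ref{TV}, then $G_d$, then the game $G$ of Proposition \ref{Coins}. If the machine halts, Proposition \ref{Complete} gives $\omega^*(G) \geq c'(1-\delta) - \delta \geq c$. If it does not, Proposition \ref{Sound} gives $\omega_{\infty}(G) \leq \varphi(c')/d + 2\delta \leq s$. $\hfill \blacksquare$

\section{Further developments: sharpness and consequences}
We now compare Theorem \ref{Main} with what polynomial-time algorithms achieve.

\subsection{The semidefinite bound}
Let $\sigma(G)$ be the maximum of
\begin{equation*}
\E \sum_{(a,a') \in R} u^q_a \cdot w^{q'}_{a'}
\end{equation*}
over real vectors such that each family $(u^q_a)_a$ and each family $(w^{q'}_{a'})_{a'}$ is orthogonal, with squared lengths summing to $1$. This semidefinite program can be solved to any fixed precision in polynomial time. Let also $\omega^{\rm co}(G) \geq \omega^*(G)$ be the value of $G$ when the provers use commuting projective measurements on one Hilbert space of arbitrary dimension. Applying the projections to the shared state gives $\omega^{\rm co}(G) \leq \sigma(G)$.

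The next proposition is due in substance to Kempe, Regev and Toner (\cite{KRT}, Sections 4 and 5). We include their argument because we need it for values far from $1$.

\begin{pro}\label{Round}
For every $d$-to-$d$ game and every $N \geq 1$,
\begin{equation*}
\frac{1}{4}\left(\frac{\sigma(G)^2}{d}\right)^N \leq \omega^*(G^N) \leq \sigma(G)^N.
\end{equation*}
If $G$ is linear, then $\omega^*(G) \geq \sigma(G)^2/(2-\sigma(G)^2)$.
\end{pro}

{\it Proof}: We first check that $\sigma(G^N) = \sigma(G)^N$. Tensor products of vectors give $\sigma(G^N) \geq \sigma(G)^N$. Conversely, let $C$ be the matrix of the objective. The program is strictly feasible, so duality provides matrices $Y,Y' \geq 0$ and a contraction $\Gamma$ with $C = Y^{1/2}\Gamma Y'^{1/2}$. The matrices $Y,Y'$ are block diagonal with one block per question, these blocks have constant diagonals $y_q, y'_{q'}$, and $\sum y_q + \sum y'_{q'} = 2\sigma(G)$. Taking tensor powers of this factorization bounds $\sigma(G^N)$ by $(\sum y_q \sum y'_{q'})^{N/2} \leq \sigma(G)^N$. Since $G^N$ is $d^N$-to-$d^N$, it now suffices to prove the lower bounds for $N=1$.

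Take optimal vectors in $\mathbb{R}^n$. Given the questions, let $p_a, p'_{a'}$ be their squared lengths. The provers proceed in rounds, each of which uses a fresh maximally entangled state of rank $n$ and a fresh shared uniform variable $t \in [0,1]$. Alice measures along the lines $\mathbb{R}u^q_a$ for which $t < p_a$, and along their common orthogonal complement. The first time she obtains one of these lines, she answers its label $a$. Bob does likewise. In a given round, each prover obtains a line with probability $1/n$, and they obtain an accepted pair with probability $\Delta/n$, where
\begin{equation*}
\Delta := \sum_{(a,a') \in R} \frac{(u^q_a \cdot w^{q'}_{a'})^2}{\max(p_a,p'_{a'})} \geq \frac{r^2}{\sum_{R} \max(p_a,p'_{a'})} \geq \frac{r^2}{2d}, \qquad r := \sum_{(a,a') \in R} u^q_a \cdot w^{q'}_{a'}.
\end{equation*}
Terms with a zero denominator are omitted. At least one prover obtains a line with probability at most $(2-\Delta)/n$. As the number of rounds grows, the winning probability is therefore, in the limit, at least $\Delta/(2-\Delta) \geq r^2/(4d)$. Jensen's inequality gives the first lower bound.

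If $G$ is linear with $k$ answers, replace $u^q_a$ by $k^{-1/2}\bigoplus_g u^q_{a+g}$, and do the same for Bob. This preserves $r$ and makes all the squared lengths equal to $1/k$. Then $\Delta \geq r^2$, and we conclude by the convexity of $r^2/(2-r^2)$ on $[-1,1]$. $\hfill \blacksquare$

\subsection{Parameter values $c = 1/2, 1/4, \dots$}
Here $\varphi(c) = c^2$, and the two sides meet.

\begin{cor}\label{Threshold}
Let $c \in \{1/2,1/4,\dots\}$, $d \in \{1,2,4,\dots\}$ and $0 < s < c$.
\begin{enumerate}
\item For $d$-to-$d$ games, deciding between $\omega_{\infty} \geq c$ and $\omega_{\infty} \leq s$ takes polynomial time if $s < c^2/d$, and is undecidable if $s > c^2/d$.
\item For linear games, deciding between $\omega^* \geq c$ and $\omega^* \leq s$ takes polynomial time if $s < c^2/(2-c^2)$, and is undecidable if $s > c^2$.
\end{enumerate}
\end{cor}

{\it Proof}: The negative assertions follow from Theorem \ref{Main}. For the positive ones, use Proposition \ref{Round}: the first alternative forces $\sigma(G) \geq c$, while the second bounds $\sigma(G)$ by a constant smaller than $c$. $\hfill \blacksquare$

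\begin{cor}
Let $\lambda, \vartheta > 0$, and let $f$ be a computable function such that
\begin{equation*}
\lambda f(G)^{\vartheta} \leq \omega^*(G) \leq f(G)
\end{equation*}
for every linear game $G$ without private coins. Then $\vartheta \geq 2$. In particular, no algorithm approximates the entangled value of unique games within a constant factor.
\end{cor}

{\it Proof}: If $\vartheta < 2$, choose $c \in \{1/2,1/4,\dots\}$ with $2c^2 < \lambda c^{\vartheta}$, and apply Theorem \ref{Main} with $d=1$ and $s = 2c^2$. A halting machine gives $f(G) \geq c$. Any other machine gives $f(G) \leq (2c^2/\lambda)^{1/\vartheta} < c$. So $f$ would solve the halting problem. $\hfill \blacksquare$ \\

By Proposition \ref{Round}, every unique game satisfies $\omega^* \geq (\omega^{\rm co})^2/4$ and $\omega_{\infty} \geq (\omega^{\rm co})^2$. The argument by which \cite{JNVWY} separates $\omega^*$ from $\omega^{\rm co}$ now shows that this quadratic loss does occur.

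\begin{cor}
For every $c \in \{1/2,1/4,\dots\}$ and $\delta > 0$, there is a linear game such that
\begin{equation*}
\omega^{\rm co}(G) \geq c, \qquad \omega^*(G) \leq \omega_{\infty}(G) \leq c^2 + \delta.
\end{equation*}
\end{cor}

{\it Proof}: Use the games of Theorem \ref{Main} with $d=1$ and $s = c^2+\delta$. If the statement failed, a machine would run forever if and only if its game satisfied $\omega^{\rm co}(G) < c$. But $\omega^{\rm co}(G)$ is the infimum of a computable sequence (\cite{DLTW}, \cite{NPA}). The set of machines which run forever would thus be recursively enumerable, which it is not. $\hfill \blacksquare$

\subsection{Parameter values $c \in [1/2,1)$}
On this interval $\varphi(1-\epsilon) = 1 - 3\epsilon/2$, and Theorem \ref{Main} reads as follows.

\begin{cor}
Let $0 < \epsilon < 1/2$.
\begin{enumerate}
\item For $d \in \{2,4,\dots\}$, it is undecidable whether a $d$-to-$d$ game satisfies $\omega^* \geq 1-\epsilon$ or $\omega^* \leq 1/d$.
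\item For $1 < C < 3/2$, it is undecidable whether a linear game satisfies $\omega^* \geq 1-\epsilon$ or $\omega^* \leq 1-C\epsilon$.
\end{enumerate}
Both statements also hold for $\omega_{\infty}$.
\end{cor}

The first statement is the form that the $2$-to-$2$ theorem takes for entangled provers. By Proposition \ref{Round}, its constant $1/d$ is optimal for $\omega_{\infty}$ as $\epsilon \rightarrow 0$, and optimal within a factor $4$ for $\omega^*$. The second statement is to be compared with the constant $4$ obtained in \cite{KRT} for linear games. We do not know where the best constant lies between $3/2$ and $4$, nor where the frontier lies between $c^2/(2-c^2)$ and $c^2$ in the second part of Corollary \ref{Threshold}.

\end{document}
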